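\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}

\title[QUE for Cat Maps with Subpolynomial Periods]{Quantum Unique Ergodicity for Cat Maps with Subpolynomial Periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how long the period of a cat map modulo $k = 1/\hbar$ must be to force all eigenstates of its quantization to equidistribute. On the $2$-torus, Kurlberg and Rudnick needed a period beyond $k^{1/2}$, and Bourgain needed $k^\varepsilon$ with $k$ prime. The counterexamples of Faure, Nonnenmacher and De Bi\`evre have periods of size $\log k$.\par
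For totally irreducible cat maps in every dimension, we prove that a period $\exp((\log k)^{1/2 + \varepsilon})$ suffices, with no condition on the factorization of $k$. It also suffices that the period modulo a single prime factor of $k$ exceed $\exp((\log k)^\varepsilon)$. The proof uses the classical relation of the quantum torus and needs no bound on exponential sums.\par
Conversely, we construct maximally scarred eigenstates on the $2$-torus with periods at least $\exp((\log k)^{1/3})$. Thus no power of $\log k$ is sufficient.
\end{abstract}

\maketitle

\section{Introduction}
\label{Section 1}
The correspondence principle suggests that the stationary states of a classically chaotic system spread evenly over phase space as $\hbar \to 0^+$. The simplest test case is a hyperbolic matrix $A \in \operatorname{SL}(2, \Z)$ acting on $\R^2/\Z^2$. It was quantized by Hannay and Berry \cite{HB1980}, and almost all of its eigenstates do equidistribute \cite{BD1996}. Whether all of them do depends on the arithmetic of $k = 1/\hbar$.\par
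More generally, let $X = \R^{2n}/\Z^{2n}$ and $A \in \operatorname{Sp}(2n, \Z)$. We assume throughout that $A$ is \emph{totally irreducible}, i.e. the characteristic polynomial of $A^s$ is irreducible over $\mathbb{Q}$ for all $s \in \N$. For $n = 1$ this is hyperbolicity, and for any $n$ it holds for a set of matrices of density one \cite{K2024}. At level $k$ we have a Hilbert space $\mathcal{H}^\hbar$, Toeplitz operators $Q_f^\hbar$ in the sense of Leung and Yau \cite{LY2021}, and unitary operators $U$ quantizing $A$ (see Section \ref{Section 2}). We say that \emph{quantum unique ergodicity (QUE)} holds along a sequence of levels $k \to \infty$ if
\begin{equation}
\label{Equation 1.1}
\langle Q_f^\hbar \psi_k, \psi_k \rangle \to \int_X f \, d^nx \, d^ny
\end{equation}
for all $f \in \mathcal{C}^\infty(X, \mathbb{C})$ and all choices of quantizations of $A$ and unit eigenvectors $\psi_k$.\par
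The relevant invariant is the \emph{period} $P(k)$, the order of $A$ modulo $k$. For $n = 1$, Kurlberg and Rudnick \cite{KR2001} proved QUE when $P(k)$ is somewhat larger than $k^{1/2}$, under a genericity condition on $k$. Bourgain \cite{B2007} lowered this to $P(k) > k^\varepsilon$ for prime $k$; see also \cite{OSV2023}. In higher dimensions, QUE was proved along a set of levels of density one by Kurlberg, Ostafe, Rudnick and Shparlinski \cite{KORS2024}, and along the powers of a suitable prime by Bhakta and Shparlinski \cite{BS2026}. On the other hand, Faure, Nonnenmacher and De Bi\`evre \cite{FND2003} showed that QUE fails for $n = 1$ along the levels with $P(k) = \operatorname{O}(\log k)$ found in \cite{BD2000}.\par
In this paper, we treat the range between $\log k$ and $k^\varepsilon$ which these works leave open. The first main result applies to arbitrary levels in all dimensions.

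\begin{theorem}
\label{Theorem 1.1}
QUE holds along every sequence of levels $k \to \infty$ such that
\begin{equation*}
\frac{\log P(k)}{\sqrt{\log k}} \to \infty.
\end{equation*}
\end{theorem}

For prime levels far less is needed. In fact, the second main result only looks at one prime factor of $k$, which may be much smaller than $k$.

\begin{theorem}
\label{Theorem 1.2}
QUE holds along every sequence of levels $k \to \infty$ having prime factors $p_k \mid k$ such that
\begin{equation*}
\frac{\log \log P(p_k)}{\sqrt{\log \log k}} \to \infty.
\end{equation*}
In particular, it suffices that $P(p_k) \geq \exp((\log k)^\varepsilon)$ for some fixed $\varepsilon > 0$.
\end{theorem}

A prime of period $t$ divides $\det(A^t - I) \neq 0$, so only $\operatorname{O}(H^2)$ primes have period at most $H$. Hence QUE holds along the primes after we discard a set with $\operatorname{O}(\exp((\log Z)^\varepsilon))$ elements up to $Z$.\par
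One might now guess that scars require logarithmic periods. The third main result shows that they do not.

\begin{theorem}
\label{Theorem 1.3}
Let $n = 1$ and $\operatorname{tr} A > 2$. There are even levels $k \to \infty$ with
\begin{equation*}
P(k) \geq \exp\left( (\log k)^{1/3} \right),
\end{equation*}
and unit eigenvectors $\psi_k$ of the standard quantization of $A$, whose semiclassical measure gives mass at least $\tfrac{1}{2}$ to the origin.
\end{theorem}

The mass $\tfrac{1}{2}$ is the largest possible by \cite{FN2004}. For these matrices, the infimum of the exponents $\kappa$ such that $P(k) \geq \exp((\log k)^\kappa)$ forces QUE therefore lies in $[\tfrac{1}{3}, \tfrac{1}{2}]$. We do not determine its exact value. Unlike \cite{B2007, BS2026, OSV2023}, we also give no rate of convergence in (\ref{Equation 1.1}).\par
We prove Theorems \ref{Theorem 1.1} and \ref{Theorem 1.2} in two stages. The first starts from the classical relation of the quantum torus, valid at all frequencies and hence at all times. It is satisfied on Fourier modes by the Toeplitz operators in a real polarization of \cite{LY2021}, which are weighted shifts of the Bohr-Sommerfeld basis. If an eigenstate is not equidistributed, this relation writes the commutator phase as a quotient of two positive definite functions. We take the logarithm of the quotient along a long arithmetic progression, and use the expansion of $A$ to make its Wiener norm small. In the second stage, Toeplitz determinants formed from this logarithm are shown to vanish, because they are rational numbers too small for their denominators. It follows that a power of $A$ satisfies a cyclotomic congruence of degree $\operatorname{o}(\log k)$.\par
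Several ingredients have earlier sources. That persistent non-commutation restricts invariant states is an idea of Narnhofer and Thirring \cite{NT1995}. The progression is found by the random sampling method of Croot, {\L}aba and Sisask \cite{CLS2013}. The use of determinants goes back to Kronecker and Pisot (see \cite{S1963}), and Konyagin \cite{K1992} applied Dobrowolski's theorem to geometric progressions modulo a prime.\par
Section \ref{Section 2} reviews the quantization. Sections \ref{Section 3}, \ref{Section 4} and \ref{Section 5} supply the tools, namely correlation functions, real lifts of commutator phases, and Toeplitz determinants. The three theorems are proved in Section \ref{Section 6}. Two auxiliary lemmas are left to the appendices.

\section{Review of Toeplitz Operators and Cat Maps on Symplectic Tori}
\label{Section 2}
This section fixes notation and contains nothing new. Write $\e(t) = e^{2\pi\sqrt{-1}t}$, $d = 2n$, $\hbar = \tfrac{1}{k}$ and $\ell = \log k$.\par
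Let $(x, y)$ be periodic coordinates on $X$. In the real polarization tangent to the fibres $\{y = \text{const}\}$, the space $\mathcal{H}^\hbar$ has an orthonormal basis $\sigma_\hbar^{[m]}$, $[m] \in (\Z/k\Z)^n$, indexed by the Bohr-Sommerfeld fibres $y = \hbar m$. For $f(x, y) = \sum_{p \in \Z^n} \widehat{f}_p(y) \e(p \cdot x)$, the Toeplitz operator of \cite[Section 6]{LY2021} is
\begin{equation*}
Q_f^\hbar \sigma_\hbar^{[m]} = \sum_{p \in \Z^n} \widehat{f}_p(\hbar m) \sigma_\hbar^{[m + p]}.
\end{equation*}
For $a = (p, q) \in \Z^d$, let $Q_a$ be the Toeplitz operator of $\e(p \cdot x + q \cdot y)$. It is unitary. For $b = (p', q')$ we have $Q_a Q_b = \e(\hbar q \cdot p') Q_{a + b}$, and therefore
\begin{equation}
\label{Equation 2.1}
Q_a Q_b = \e(\hbar \omega(a, b)) Q_b Q_a, \quad \text{where } \omega(a, b) = q \cdot p' - p \cdot q'.
\end{equation}

\begin{definition}
A \emph{quantization} of $A$ at level $k$ is a unitary operator $U$ on $\mathcal{H}^\hbar$ such that $U^{-1} Q_a U$ is a scalar multiple of $Q_{Aa}$ for all $a \in \Z^d$.
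\end{definition}

Thus $A$ acts on frequencies and its transpose acts on $X$. The usual propagators, with any admissible boundary conditions, are of this form (see \cite{BD1996, DJ2021}). The Weyl operators $W_a = \e(\tfrac{1}{2} \hbar p \cdot q) Q_a$ satisfy
\begin{equation}
\label{Equation 2.2}
W_a W_b = \e(\tfrac{1}{2} \hbar \omega(a, b)) W_{a + b}.
\end{equation}
For even $k$ we have $W_a = I$ whenever $a \in k\Z^d$, and there is a unitary $U$ with $U^{-1} W_a U = W_{Aa}$ for all $a$ \cite{DJ2021}. We call it the \emph{standard quantization}. Along a subsequence, the left side of (\ref{Equation 1.1}) converges for all $f$ to $\int_X f \, d\mu$, where $\mu$ is a probability measure called the \emph{semiclassical measure}. Since $\lVert W_a - Q_a \rVert \to 0$ for fixed $a$, Weyl quantization gives the same measure.

\begin{definition}
Let $a \in \Z^d \setminus \{0\}$ and $0 < c < 1$. A level $k$ is \emph{$(a, c)$-biased} if some quantization of $A$ at level $k$ has a unit eigenvector $\psi$ with $\lvert \langle Q_a \psi, \psi \rangle \rvert \geq c$.
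\end{definition}

The Fourier series of a smooth function converges absolutely. So if QUE fails along a sequence, then for some pair $(a, c)$ infinitely many of its terms are $(a, c)$-biased. We fix such a pair and simply say \emph{biased}. Unless stated otherwise, constants $C$ and the meaning of `$k$ large' depend only on $A$, $a$ and $c$, and $C$ may change from line to line.

\section{Correlation Functions of Eigenstates}
\label{Section 3}
In this section, we shall extract the only property of eigenstates which the proofs of Theorems \ref{Theorem 1.1} and \ref{Theorem 1.2} use. It concerns the integers
\begin{equation*}
u_t = \omega(A^t a, a), \quad t \in \Z.
\end{equation*}

\begin{proposition}
\label{Proposition 3.1}
If $k$ is biased, then there are finitely supported probability measures $\nu, \check{\nu}$ on $\R/\Z$ with $\nu(\{0\}) \geq c^2$ such that $F(t) = \int \e(t\xi) \, d\nu(\xi)$ and $\check{F}(t) = \int \e(t\xi) \, d\check{\nu}(\xi)$ satisfy
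\begin{equation}
\label{Equation 3.1}
F(t) = \e(\hbar u_t) \check{F}(t), \quad \text{for all } t \in \Z.
\end{equation}
\end{proposition}
\begin{proof}
Multiplying $U$ by a scalar, we may assume $U\psi = \psi$. Put $V_t = U^{-t} Q_a U^t$. This is a multiple of $Q_{A^t a}$, so (\ref{Equation 2.1}) gives $Q_a^* V_t = \e(\hbar u_t) V_t Q_a^*$. Taking expectations in $\psi$, we get
\begin{equation*}
\langle U^{-t} Q_a \psi, Q_a \psi \rangle = \e(\hbar u_t) \langle U^t Q_a^* \psi, Q_a^* \psi \rangle.
\end{equation*}
Let $\nu$ be the spectral measure of $U^{-1}$ at $Q_a \psi$, and $\check{\nu}$ that of $U$ at $Q_a^* \psi$. As $U\psi = \psi$, we have $\nu(\{0\}) \geq \lvert \langle Q_a \psi, \psi \rangle \rvert^2 \geq c^2$.
\end{proof}

The next lemma lets us pass from congruences for $u_t$ to congruences for matrices.

\begin{lemma}
\label{Lemma 3.2}
Let $s \in \N$ and let $\lambda$ be the spectral radius of $A$.
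\begin{enumerate}
\item The vectors $A^{is} a$, $0 \leq i < d$, form a basis of a subgroup of $\Z^d$ of finite index $\iota_s$, which is stable under $A^{\pm s}$.
\item We have $\lambda > 1$ and $C^{-1} \lambda^t \leq \lvert A^t a \rvert \leq C \lambda^t$ for all $t \geq 0$.
\item Let $Y$ be an integer matrix commuting with $A$, $\tau \in \Z$ and $q \in \N$. If $\omega(A^{\tau + is} Y a, a) \equiv 0 \pmod q$ for $0 \leq i < d$, then $\iota_s^2 Y \equiv 0 \pmod q$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The characteristic polynomial of $A^s$ is irreducible, monic and has constant term $1$. The claim follows from the Cayley-Hamilton Theorem.\par
(2) If $\lambda \leq 1$, all eigenvalues are roots of unity by Kronecker's Theorem, contradicting total irreducibility. As $A$ is diagonalizable, $\lVert A^t \rVert$ is comparable to $\lambda^t$. By (1), $\lVert A^t \rVert \leq C \max_{i < d} \lvert A^i A^t a \rvert \leq C \lvert A^t a \rvert$.\par
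(3) By (1), the congruence holds for all $i \in \Z$. Since $A$ is symplectic, $\omega(A^\tau Y A^{is} a, A^{js} a) \equiv 0$ for all $i, j$. Hence $\iota_s^2 \omega(A^\tau Y b, b') \equiv 0$ for all $b, b' \in \Z^d$. Both $\omega$ and $A$ are unimodular, so $\iota_s^2 Y \equiv 0$.
\end{proof}

\section{Almost Periods and Real Lifts of Commutator Phases}
\label{Section 4}
Formula (\ref{Equation 3.1}) determines $\hbar u_t$ only modulo $\Z$. In this section, we shall find progressions on which it has a well behaved real lift. Throughout, $k$ is biased and $F, \check{F}$ are as in Proposition \ref{Proposition 3.1}.

\subsection{Almost periods}
\quad\par
The proof of the following lemma is the sampling argument of \cite{CLS2013}.

\begin{lemma}
\label{Lemma 4.1}
Let $L \in \N$ and $0 < \delta \leq \tfrac{1}{2}$. For all sufficiently large $T \in \N$, there exist $h \in \N$ with
\begin{equation}
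\label{Equation 4.1}
\log h \leq C \delta^{-2} \log^2(L/\delta)
\end{equation}
and $E \subset \{1, ..., T\}$ with $\lvert E \rvert \geq c^2 T/8$, such that for all $\tau \in E$ and $0 \leq j \leq L$,
\begin{equation*}
\lvert F(\tau) \rvert \geq \tfrac{1}{2} c^2, \quad \lvert F(\tau + jh) - F(\tau) \rvert \leq \tfrac{1}{2} c^2 \delta, \quad \lvert \check{F}(\tau + jh) - \check{F}(\tau) \rvert \leq \tfrac{1}{2} c^2 \delta.
\end{equation*}
Here $C$ depends only on $c$, while the lower bound on $T$ may depend on all the data.
\end{lemma}
\begin{proof}
Put $\varepsilon = c^2 \delta/6$ and $D = \lceil 4 \varepsilon^{-2} \log(128(L + 1)/c^2) \rceil$. Draw independent samples $\xi_1, ..., \xi_D$ from $\nu$ and $\check{\xi}_1, ..., \check{\xi}_D$ from $\check{\nu}$, and set
\begin{equation*}
G(t) = \frac{1}{D} \sum_{i=1}^D \e(t \xi_i), \quad \check{G}(t) = \frac{1}{D} \sum_{i=1}^D \e(t \check{\xi}_i).
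\end{equation*}
Call $t$ \emph{bad} if $\lvert G(t) - F(t) \rvert > \varepsilon$ or $\lvert \check{G}(t) - \check{F}(t) \rvert > \varepsilon$. By Hoeffding's inequality applied to real and imaginary parts, each $t$ is bad with probability at most $8 e^{-D\varepsilon^2/4} \leq c^2/(16(L + 1))$. Fix samples for which at most $c^2 T/(8(L + 1))$ integers in $[1, 2T]$ are bad.\par
By Dirichlet's Theorem, there is a positive integer $h \leq h_0 := \lceil 2\pi L/\varepsilon \rceil^{2D}$ such that all $h\xi_i$ and $h\check{\xi}_i$ lie within $\varepsilon/(2\pi L)$ of $\Z$. This $h$ satisfies (\ref{Equation 4.1}). For $0 \leq j \leq L$, a shift by $jh$ changes $G$ and $\check{G}$ by at most $\varepsilon$.\par
The mean of $F$ over $\{1, ..., T\}$ tends to $\nu(\{0\}) \geq c^2$, and $\lvert F \rvert \leq 1$. So for large $T$, at least $c^2 T/4$ integers $\tau \in [1, T]$ satisfy $\lvert F(\tau) \rvert \geq c^2/2$. Take also $T \geq L h_0$, and remove those $\tau$ for which some $\tau + jh$, $0 \leq j \leq L$, is bad. At most $c^2 T/8$ are removed. On the remaining set $E$, both differences in the statement are at most $3\varepsilon = c^2\delta/2$.
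\end{proof}

\subsection{Wiener norms}
\quad\par
We measure lifts by the total mass of their Fourier transforms.

\begin{definition}
The \emph{Wiener norm} $\lVert \theta \rVert_W$ of a sequence $\theta = (\theta_j)_{0 \leq j \leq L}$ is the infimum of the total variations of the complex measures $\eta$ on $\R/\Z$ such that $\theta_j = \int \e(j\xi) \, d\eta(\xi)$ for $0 \leq j \leq L$.
\end{definition}

By convolution of measures, this norm is submultiplicative for the pointwise product. The choice $d\eta = \sum_j \theta_j \e(-j\xi) \, d\xi$ shows that $\lVert \theta \rVert_W \leq (L + 1) \lVert \theta \rVert_\infty$. Put $\gamma = 3/c^2$.

\begin{lemma}
\label{Lemma 4.3}
In the situation of Lemma \ref{Lemma 4.1}, for each $\tau \in E$ there is a sequence $\theta^\tau = (\theta_j^\tau)_{0 \leq j \leq L}$ such that
\begin{equation*}
\theta_j^\tau \in \hbar (u_{\tau + jh} - u_\tau) + \Z, \quad \lVert \theta^\tau \rVert_\infty \leq \delta, \quad \lVert \theta^\tau \rVert_W \leq \gamma^{m_0}, \quad \text{where } m_0 = \left\lceil \frac{\log(L + 1)}{\log(1/\delta)} \right\rceil.
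\end{equation*}
\end{lemma}
\begin{proof}
By (\ref{Equation 3.1}), $\lvert \check{F}(\tau) \rvert = \lvert F(\tau) \rvert \geq c^2/2$. Define
\begin{equation*}
g_j = \frac{F(\tau + jh)}{F(\tau)} - 1, \quad \check{g}_j = \frac{\check{F}(\tau + jh)}{\check{F}(\tau)} - 1.
\end{equation*}
The sequence $j \mapsto F(\tau + jh)$ is represented by the image of $\e(\tau\xi) \, d\nu(\xi)$ under $\xi \mapsto h\xi$, so its Wiener norm is at most $1$. Hence $\lVert g \rVert_W \leq \gamma$ and $\lVert g \rVert_\infty \leq \delta$, and likewise for $\check{g}$. Using the power series of the logarithm, put
\begin{equation*}
\theta^\tau = \frac{\log(1 + g) - \log(1 + \check{g})}{2\pi\sqrt{-1}}.
\end{equation*}
Then $\e(\theta_j^\tau) = \e(\hbar(u_{\tau + jh} - u_\tau))$ by (\ref{Equation 3.1}), and $\lvert \theta_j^\tau \rvert \leq 4\delta/(2\pi) \leq \delta$. We estimate the first $m_0$ terms of each series by submultiplicativity, and the others by their supremum norms:
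\begin{equation*}
\lVert \theta^\tau \rVert_W \leq \frac{1}{\pi} \left( \sum_{m=1}^{m_0} \gamma^m + (L + 1) \sum_{m > m_0} \delta^m \right) \leq \frac{1}{\pi} \left( \frac{3}{2} \gamma^{m_0} + 1 \right) \leq \gamma^{m_0}. \qedhere
\end{equation*}
\end{proof}

\section{Toeplitz Determinants and Cyclotomic Recurrences}
\label{Section 5}
In this section, we shall show that a lift of small Wiener norm satisfies an exact recurrence whose characteristic roots are roots of unity.\par
Let $\hgt(\alpha)$ be the absolute logarithmic Weil height of an algebraic number $\alpha$. We use three known facts. First, $\hgt(\alpha^N) = N \hgt(\alpha)$ for $N \in \N$. Second, if $\Psi \in \Z[z]$ is non-zero with roots $\beta_i$, counted with multiplicity, then $\sum_i \hgt(\beta_i)$ is at most the logarithmic Mahler measure of $\Psi$, whence
\begin{equation}
\label{Equation 5.1}
\sum_i \hgt(\beta_i) \leq \log \max_{\lvert z \rvert = 1} \lvert \Psi(z) \rvert.
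\end{equation}
Third, by Dobrowolski's Theorem \cite{D1979}, there is an absolute constant $c_0 > 0$ such that every non-zero algebraic number $\alpha$ which is not a root of unity satisfies
\begin{equation}
\label{Equation 5.2}
(\deg \alpha) \hgt(\alpha) \geq c_0 (\log(3 \deg \alpha))^{-3}.
\end{equation}

\begin{proposition}
\label{Proposition 5.1}
Let $g \in \N$ and let $k$ be large in terms of $g$. Put $L = \lceil \ell^2 \rceil$ and let $w \geq 2$. Let $(v_j)_{j \in \Z}$ be integers such that all Toeplitz matrices $(v_{t + i - j})_{i, j}$, $t \in \Z$, have rank at most $g$. Suppose that
\begin{equation*}
\theta_j \in \hbar v_j + \Z \quad (0 \leq j \leq L) \quad \text{and} \quad \lVert \theta \rVert_W \leq e^{-w/2}.
\end{equation*}
Then there is a (possibly empty) product of cyclotomic polynomials $\Phi(z) = \sum_{i=0}^m \phi_i z^{m - i}$, of degree $m \leq 2g\ell/w$, such that $\sum_{i=0}^m \phi_i v_{t - i} \equiv 0 \pmod k$ for at least $L/2$ consecutive integers $t$.
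\end{proposition}
\begin{proof}
Put $r = \lfloor 2g\ell/w \rfloor + 1$, $\mathcal{I} = \{r, ..., L - r\}$ and $N = L - 2r$. For large $k$ we have $N \geq L/2$. Define
\begin{equation*}
S_m(t) = (\theta_{t + i - j})_{0 \leq i, j < m}, \quad D_m(t) = \det S_m(t), \quad D_0(t) = 1.
\end{equation*}
The $m \times m$ matrix $(\e((t + i - j)\xi))_{i, j}$ has rank one and trace norm $m$. Integrating, we see that $S_m(t)$ has trace norm at most $m e^{-w/2}$. The inequality of arithmetic and geometric means for the singular values gives
\begin{equation*}
\lvert D_r(t) \rvert \leq e^{-wr/2} < k^{-g}, \quad \text{for all } t \in \mathcal{I}.
\end{equation*}
On the other hand, $S_r(t)$ is an integer matrix plus $\hbar$ times an integer matrix of rank at most $g$. Expand its determinant by multilinearity in the columns. Terms with more than $g$ columns from the second matrix vanish, so $D_r(t) \in k^{-g} \Z$. Therefore $D_r = 0$ on $\mathcal{I}$.\par
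Let $m \geq 0$ be least such that $D_{m + 1} = 0$ on $\mathcal{I}$. Then $m \leq r - 1 \leq 2g\ell/w$. If $m = 0$, then $\theta = 0$ on $\mathcal{I}$ and we take $\Phi = 1$. Suppose $m \geq 1$. The Desnanot-Jacobi identity gives
\begin{equation*}
D_m(t)^2 - D_m(t - 1) D_m(t + 1) = D_{m + 1}(t) D_{m - 1}(t) = 0, \quad \text{for all } t \in \mathcal{I}.
\end{equation*}
A zero of $D_m$ in $\mathcal{I}$ would thus spread to its neighbours and so to all of $\mathcal{I}$. By the choice of $m$, $D_m$ has no zero in $\mathcal{I}$.\par
Put $R_t = (\theta_t, \theta_{t - 1}, ..., \theta_{t - m}) \in \mathbb{Q}^{m + 1}$. For $t \in \mathcal{I}$, the singular matrix $S_{m + 1}(t)$ has rows $R_t, ..., R_{t + m}$, and both its upper left and lower right $m \times m$ corners equal the invertible matrix $S_m(t)$. So its first $m$ rows and its last $m$ rows span the same hyperplane, which is consequently independent of $t \in \mathcal{I}$. A rational normal vector $(\phi_0, ..., \phi_m)$ has $\phi_0 \phi_m \neq 0$, again by invertibility of the corners. Normalizing $\phi_0 = 1$, we obtain
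\begin{equation}
\label{Equation 5.3}
\sum_{i=0}^m \phi_i \theta_{t - i} = 0, \quad \text{for } r \leq t \leq L - r + m.
\end{equation}
Let $\alpha_1, ..., \alpha_m \neq 0$ be the roots of $\Phi(z) = \sum_i \phi_i z^{m - i}$, and let $\Gamma$ be its companion matrix. By (\ref{Equation 5.3}), $S_m(t + 1) = \Gamma S_m(t)$ for $t \in \mathcal{I}$. Hence
\begin{equation*}
\Psi(z) := k^{2g} \det(z S_m(r) - S_m(L - r)) = k^{2g} D_m(r) \prod_{i=1}^m (z - \alpha_i^N).
\end{equation*}
The column expansion used above, now with a matrix of rank at most $2g$ over $\mathbb{Q}(z)$, shows that $\Psi \in \Z[z]$. For $\lvert z \rvert = 1$, the matrix $z S_m(r) - S_m(L - r)$ has trace norm at most $2m e^{-w/2} \leq m$, so $\lvert \Psi(z) \rvert \leq k^{2g}$. By (\ref{Equation 5.1}),
\begin{equation*}
\sum_{i=1}^m \hgt(\alpha_i) \leq \frac{2g\ell}{N} \leq \frac{4g}{\ell}.
\end{equation*}
If some $\alpha_i$ were not a root of unity, its conjugates would contribute at least $c_0 (\log(3g\ell))^{-3}$ to this sum by (\ref{Equation 5.2}). This is impossible for large $k$. So the monic polynomial $\Phi \in \mathbb{Q}[z]$ is a product of cyclotomic polynomials. In particular the $\phi_i$ are integers, and (\ref{Equation 5.3}) gives the congruences.
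\end{proof}

\section{Quantum Unique Ergodicity on Symplectic Tori}
\label{Section 6}
We now come to the proofs of the main results.

\subsection{Construction of a cyclotomic congruence at a biased level}
\quad\par
At the levels used in \cite{FND2003}, one has $A^h - I \equiv 0 \pmod k$ for a small $h$. We shall prove a weaker congruence of this kind at every biased level. The obstacle is that Lemma \ref{Lemma 4.3} only bounds Wiener norms by a large number, whereas Proposition \ref{Proposition 5.1} needs a small one. Since $A$ expands, the lifts at distant times satisfy a linear relation with very large coefficients. Dividing this relation by its size and rounding will give the required gain.

\begin{proposition}
\label{Proposition 6.1}
There is a constant $C_* \geq 1$ with the following property. Let $k$ be large and biased, and let $\sqrt{\log \ell} \leq w \leq \log \ell$. Then there exist $h, \Delta \in \N$ and a product $\Phi$ of cyclotomic polynomials such that
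\begin{equation*}
\Delta \, \Phi(A^h) \equiv 0 \pmod k, \quad \log h \leq e^{C_* w}, \quad \Delta \leq e^{C_* w}, \quad \deg \Phi \leq \frac{C_* \ell}{w}.
\end{equation*}
\end{proposition}
\begin{proof}
We first choose the parameters, noting that $w \to \infty$ with $k$. Let $J$ be given by Lemma \ref{Lemma A.1} for the density $c^2/8$, and put
\begin{equation*}
L = \lceil \ell^2 \rceil, \quad B = \lceil e^w \rceil, \quad t_0 = \lceil (d + 2) w/\log \lambda \rceil.
\end{equation*}
Suppose $1 \leq s \leq J$ and $t$ is a multiple of $s$ with $t_0 \leq t \leq J t_0$. By Lemma \ref{Lemma 3.2} (1) and (2), we can write
\begin{equation}
\label{Equation 6.1}
A^t a = \sum_{i=0}^{d - 1} n_i A^{is} a, \quad n_i \in \Z, \quad \text{with } B^{d + 1} \leq M := \max_i \lvert n_i \rvert \leq e^{C_0 w},
\end{equation}
where $C_0$ is a constant independent of $s$ and $t$. Put $C_1 = \max(C_0 + 1, 12 \log \gamma)$ and $\delta = e^{-C_1 w}$.\par
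Apply Lemmas \ref{Lemma 4.1} and \ref{Lemma 4.3}, with $T$ large enough for Lemma \ref{Lemma A.1} as well. Since $\log(L + 1) \leq 3w^2$, we have $m_0 \leq 3w/C_1 + 1$. We obtain $h$, $E$ and sequences $\theta^\tau$, $\tau \in E$, with
\begin{equation*}
\log h \leq e^{Cw}, \quad \lVert \theta^\tau \rVert_\infty \leq \delta, \quad \lVert \theta^\tau \rVert_W \leq \gamma e^{w/4}.
\end{equation*}
By Lemma \ref{Lemma A.1}, there are $s, t$ as above and $\tau_0 \in \Z$ such that $\tau_0 + is$ and $\tau_0 + t + is$ lie in $E$ for $0 \leq i \leq 2d$. Let $\mathcal{T} = \{\tau_0 + is : 0 \leq i < d\}$.\par
By (\ref{Equation 6.1}), $u_{\tau + t} = \sum_i n_i u_{\tau + is}$ for all $\tau \in \Z$. So for $\tau \in \mathcal{T}$, the sequence $\theta^{\tau + t} - \sum_i n_i \theta^{\tau + is}$ is integer valued. It is bounded by $(dM + 1)\delta < 1$, whence
\begin{equation}
\label{Equation 6.2}
\theta^{\tau + t} = \sum_{i=0}^{d - 1} n_i \theta^{\tau + is}.
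\end{equation}
By Dirichlet's Theorem, there are integers $1 \leq q \leq B^d$ and $b_0, ..., b_{d - 1}$ with $\lvert b_i - q n_i/M \rvert \leq 1/B$. We have $\lvert b_i \rvert \leq q$, with equality when $\lvert n_i \rvert = M$. Put $Y = \sum_i b_i A^{is}$. This is a non-zero polynomial in $A^s$ of degree less than $d$, so $\det Y \neq 0$ by irreducibility. Also $\lvert \det Y \rvert \leq e^{Cw}$. For $\tau \in \mathcal{T}$, (\ref{Equation 6.2}) gives
\begin{equation*}
\Theta^\tau := \sum_{i=0}^{d - 1} b_i \theta^{\tau + is} = \frac{q}{M} \theta^{\tau + t} + \sum_{i=0}^{d - 1} \left( b_i - \frac{q n_i}{M} \right) \theta^{\tau + is}.
\end{equation*}
As $q/M \leq 1/B$, we conclude that $\lVert \Theta^\tau \rVert_W \leq (d + 1) \gamma e^{w/4}/B \leq e^{-w/2}$.\par
Because the $b_i$ are integers, $\Theta_j^\tau \in \hbar v_j + \Z$, where
\begin{equation*}
v_j = \omega(A^{\tau + jh} Y a, a) - \omega(A^\tau Y a, a).
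\end{equation*}
Up to an additive constant, $v_{i - j}$ equals $\omega(A^{\tau + ih} Y a, A^{jh} a)$. So the Toeplitz matrices of $v$ have rank at most $d + 1$. Proposition \ref{Proposition 5.1} now gives a product $\Phi_\tau$ of cyclotomic polynomials, of degree at most $2(d + 1)\ell/w$. Subtracting consecutive congruences removes the constant term of $v_j$ and yields
\begin{equation*}
\omega(A^{\tau + jh} (A^h - I) \Phi_\tau(A^h) Y a, a) \equiv 0 \pmod k
\end{equation*}
for at least $d$ consecutive $j$. By the Cayley-Hamilton Theorem for $A^h$, this holds for all $j \in \Z$. It therefore remains true when $\Phi_\tau$ is replaced by any multiple in $\Z[z]$.\par
Put $\Phi(z) = (z - 1) \prod_{\tau \in \mathcal{T}} \Phi_\tau(z)$. Then $\omega(A^\tau \Phi(A^h) Y a, a) \equiv 0 \pmod k$ for all $\tau \in \mathcal{T}$. By Lemma \ref{Lemma 3.2} (3), $\iota_s^2 \Phi(A^h) Y \equiv 0 \pmod k$. Multiplying by the adjugate of $Y$, we get the proposition with $\Delta = \iota_s^2 \lvert \det Y \rvert$.
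\end{proof}

\subsection{Period estimations}
\quad\par
The polynomial $\Phi$ may have multiple roots, so repeated prime factors of $k$ need a separate argument. Let $k_0$ be the product of the primes dividing $k$, multiplied by $2$ if $4 \mid k$.

\begin{lemma}
\label{Lemma 6.2}
If $k$ is biased, then $P(k) \leq C P(k_0)$.
\end{lemma}
\begin{proof}
Put $A_0 = A^{P(k_0)}$. The order of $A_0$ modulo the $p$-part of $k$ is a power $p^{\kappa_p}$, and $P(k)/P(k_0) = \prod_{p \mid k} p^{\kappa_p}$. It suffices to bound each $p^{\kappa_p}$ by a constant, as this also bounds the number of non-trivial factors.\par
Fix $p$ with $\kappa = \kappa_p \geq 1$. Let $\operatorname{val}$ be the $p$-adic valuation, which for a matrix means the minimum over its entries. We have $\operatorname{val}(A_0 - I) \geq 1$. If $p = 2$, then $\kappa \geq 1$ forces $4 \mid k$, so $\operatorname{val}(A_0 - I) \geq 2$. In both cases the binomial theorem gives
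\begin{equation*}
\operatorname{val}(A_0^m - I) = \operatorname{val}(A_0 - I) + \operatorname{val}(m), \quad \text{for all } m \in \N.
\end{equation*}
In particular, $\operatorname{val}(k) = \operatorname{val}(A_0 - I) + \kappa \geq \kappa + 1$. Put $q = p^{\lceil \kappa/2 \rceil}$ and $h = P(k)/q$. Then $q^2 \mid k$ and $A^h = I + (k/q) Y$ for an integer matrix $Y \not\equiv 0 \pmod p$ commuting with $A$. It follows that $A^{jh} \equiv I + j (k/q) Y \pmod k$, and so
\begin{equation*}
\e(\hbar u_{\tau + jh}) = \e(\hbar u_\tau) \e(j z_\tau/q), \quad \text{where } z_\tau = \omega(A^\tau Y a, a).
\end{equation*}
Substitute $t = \tau + jh$ in (\ref{Equation 3.1}) and take the mean over $j \in \N$. This gives
\begin{equation*}
\int_{\{h\xi = 0\}} \e(\tau\xi) \, d\nu(\xi) = \e(\hbar u_\tau) \int_{\{h\xi = -z_\tau/q\}} \e(\tau\xi) \, d\check{\nu}(\xi).
\end{equation*}
The left side is bounded by $1$ and has mean $\nu(\{0\}) \geq c^2$ in $\tau$. For large $T$, its modulus is thus at least $c^2/2$ for at least $c^2 T/4$ integers $\tau \in [1, T]$. For these $\tau$, the point $-z_\tau/q$ is an atom of mass at least $c^2/2$ for the image of $\check{\nu}$ under $\xi \mapsto h\xi$. There are at most $2/c^2$ such atoms. Hence $z_\tau$ is constant modulo $q$ on a set of at least $c^4 T/8$ integers in $[1, T]$.\par
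By Lemma \ref{Lemma A.1}, there are $\tau$ and $s \leq C$ such that $z_{\tau + (i + 1)s} \equiv z_{\tau + is} \pmod q$ for $0 \leq i < d$. By Lemma \ref{Lemma 3.2} (3), $\iota_s^2 (A^s - I) Y \equiv 0 \pmod q$. Since $Y$ has an entry prime to $p$, $q$ divides the non-zero integer $\iota_s^2 \det(A^s - I)$. Thus $p^\kappa \leq q^2 \leq C$.
\end{proof}

Now let $h, \Delta, \Phi$ be as in Proposition \ref{Proposition 6.1}, and let $\Delta_A$ be the absolute value of the discriminant of the characteristic polynomial of $A$. Suppose $p \mid k$ is a prime not dividing $\Delta \Delta_A$. Then $A$ is diagonalizable over $\overline{\mathbb{F}}_p$, and each eigenvalue $\alpha$ satisfies $\Phi(\alpha^h) = 0$. So $\alpha^{hN} = 1$, where $N$ is the order of some complex root of $\Phi$. Therefore
\begin{equation}
\label{Equation 6.3}
P(p) \ \text{ divides } \ h \cdot \operatorname{lcm}(N_1, ..., N_d),
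\end{equation}
where each $N_i$ is the order of a complex root of $\Phi$. For the remaining primes we use the trivial bound $P(q) \leq q^{d^2}$, valid for all $q \in \N$.

\begin{theorem}
($=$ Theorem \ref{Theorem 1.1}) QUE holds along every sequence of levels $k \to \infty$ such that $\log P(k)/\sqrt{\log k} \to \infty$.
\end{theorem}
\begin{proof}
It suffices to show that $\log P(k) \leq C \sqrt{\ell}$ for all large biased $k$. Apply Proposition \ref{Proposition 6.1} with $w = (\log \ell)/(2C_*)$. Then $\log h \leq \sqrt{\ell}$, $\Delta \leq \sqrt{\ell}$ and $\deg \Phi \leq C\ell/\log \ell$. Let $N_\Phi$ be the least common multiple of the orders of the roots of $\Phi$. Lemma \ref{Lemma B.1} with $Z = \sqrt{\ell}$ gives $\log N_\Phi \leq C \sqrt{\ell}$.\par
The part of $k_0$ composed of primes dividing $2\Delta\Delta_A$ is at most $4\Delta\Delta_A$. The other part is squarefree, and its period divides $h N_\Phi$ by (\ref{Equation 6.3}). By Lemma \ref{Lemma 6.2},
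\begin{equation*}
P(k) \leq C P(k_0) \leq C (4\Delta\Delta_A)^{d^2} h N_\Phi \leq e^{C\sqrt{\ell}}. \qedhere
\end{equation*}
\end{proof}

\begin{theorem}
($=$ Theorem \ref{Theorem 1.2}) QUE holds along every sequence of levels $k \to \infty$ having prime factors $p_k$ such that $\log \log P(p_k)/\sqrt{\log \log k} \to \infty$.
\end{theorem}
\begin{proof}
Let $k$ be large and biased, and apply Proposition \ref{Proposition 6.1} with $w = \sqrt{\log \ell}$. Euler's function satisfies $N \leq 2\varphi(N)^2$, so every root of $\Phi$ has order at most $C\ell^2$. For every prime $p \mid k$, (\ref{Equation 6.3}) or the trivial bound gives
\begin{equation*}
P(p) \leq \max\left( h (C\ell^2)^d, (\Delta\Delta_A)^{d^2} \right) \leq \exp\left( e^{C\sqrt{\log \ell}} \right).
\end{equation*}
So only finitely many levels in the sequence are biased.
\end{proof}

\subsection{Scarred eigenstates with long periods}
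\quad\par
Proposition \ref{Proposition 6.1} suggests looking for scars at levels which are values of a product of cyclotomic polynomials. A single linear factor gives levels like those of \cite{BD2000, FND2003}. We shall use many factors of coprime orders.\par
Let $n = 1$ and $\operatorname{tr} A > 2$, so that the eigenvalues of $A$ are $\lambda^{\pm 1}$. In this subsection, constants depend only on $A$. The integers $\rho_t = (\lambda^t - \lambda^{-t})/(\lambda - \lambda^{-1})$ form a Lucas sequence, and satisfy
\begin{equation}
\label{Equation 6.4}
A^t = \rho_t A - \rho_{t - 1} I \quad (t \in \Z), \qquad \gcd(\rho_t, \rho_{t'}) = \rho_{\gcd(t, t')} \quad (t, t' \in \N).
\end{equation}

\begin{theorem}
($=$ Theorem \ref{Theorem 1.3}) There are even levels $k \to \infty$ with $P(k) \geq \exp((\log k)^{1/3})$, and unit eigenvectors of the standard quantization of $A$, whose semiclassical measure $\mu$ satisfies $\mu(\{0\}) \geq \tfrac{1}{2}$.
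\end{theorem}
\begin{proof}
The sequence $\rho_t$ is periodic modulo $4$ and $\rho_0 = 0$, so we can fix $R_0 \in \N$ with $4 \mid \rho_{R_0}$. Let $N$ be a large integer, $\mathcal{P}$ the set of odd primes up to $N$, and $R$ the least multiple of $R_0$ exceeding $N\sqrt{\log N}$. Define an even integer $k$ and a polynomial $\Phi$ by
\begin{equation*}
2k = \rho_R \prod_{p \in \mathcal{P}} \frac{\rho_{pR}}{\rho_R}, \quad \Phi(z) = (1 - z) \prod_{p \in \mathcal{P}} \frac{1 - z^p}{1 - z}.
\end{equation*}
The degree $m = 1 + \sum_{p \in \mathcal{P}} (p - 1)$ of $\Phi$ is odd, and
\begin{equation}
\label{Equation 6.5}
2k (\lambda - \lambda^{-1}) = \lambda^{mR} \Phi(\lambda^{-2R}).
\end{equation}
By Chebyshev's estimates, $\lvert \mathcal{P} \rvert \leq CN/\log N$, and hence $\log k \leq CN^3/\sqrt{\log N}$.\par
We first bound the period $t = P(k)$ from below. Let $\beta \neq 0$ be the upper right entry of $A$. By (\ref{Equation 6.4}), $k \mid \beta\rho_t$. For $p \in \mathcal{P}$, the integer $\rho_{pR}/\rho_R$ divides both $k$ and $\rho_{pR}$, so it divides $\beta\rho_{\gcd(t, pR)}$. If $p \nmid t$, this implies $\lambda^{2R} \leq \rho_{pR}/\rho_R \leq \lvert \beta \rvert \rho_R$, which is false for large $N$. So every $p \in \mathcal{P}$ divides $P(k)$, and $\log P(k) \geq N/2 \geq (\log k)^{1/3}$ for large $N$.\par
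Next, we find many times at which observables almost commute. Write $1/\Phi(z) = \sum_{j \geq 0} b_j z^j$, where $b_j \in \Z$. The roots of $\Phi$ are simple. If $\zeta$ is a root of order $p_0 \in \mathcal{P}$, then $\lvert 1 - \zeta^p \rvert / \lvert 1 - \zeta \rvert \geq 1/N$ for $p \neq p_0$, so $\lvert \Phi'(\zeta) \rvert \geq N^{-\lvert \mathcal{P} \rvert}$. Also $\lvert \Phi'(1) \rvert \geq 1$. Partial fractions give $\lvert b_j \rvert \leq m N^{\lvert \mathcal{P} \rvert} \leq e^{CN}$ for all $j$. By (\ref{Equation 6.5}),
\begin{equation*}
\frac{\rho_t}{2k} = \sum_{j \geq 0} b_j \left( \lambda^{t - (m + 2j)R} - \lambda^{-t - (m + 2j)R} \right).
\end{equation*}
Since $\lambda^i + \lambda^{-i} \in \Z$, we have $\dist(\lambda^i, \Z) \leq \lambda^{-\lvert i \rvert}$ for all $i \in \Z$. As $m$ is odd, it follows that
\begin{equation*}
\dist\left( \frac{\rho_t}{2k}, \Z \right) \leq e^{CN} \lambda^{-\dist(t, R + 2R\Z)}, \quad \text{for all } t \in \Z.
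\end{equation*}
Let $T = 2R \cdot P(2k)$, and let $\mathcal{S}$ be the set of integers $0 \leq t < T$ with $\dist(t, 2R\Z) \leq R/2 - N(\log N)^{1/4}$. Then $\lvert \mathcal{S} \rvert / T \to \tfrac{1}{2}$ as $N \to \infty$. Differences of elements of $\mathcal{S}$ stay at distance at least $2N(\log N)^{1/4}$ from $R + 2R\Z$. Let $\mathcal{B} = \{0, \pm(1, 0), \pm(0, 1)\}$. By (\ref{Equation 6.4}), for large $N$,
\begin{equation}
\label{Equation 6.6}
\dist\left( \tfrac{1}{2} \hbar \omega(A^t b, A^{t'} b'), \Z \right) \leq e^{-N}, \quad \text{for all } t, t' \in \mathcal{S} \text{ and } b, b' \in \mathcal{B}.
\end{equation}
\par
We now produce a localized state by a trace computation. Define
\begin{equation*}
H = \frac{1}{2} I + \frac{1}{8} \sum_{b \in \mathcal{B} \setminus \{0\}} W_b, \quad H_t = U^{-t} H U^t, \quad H_{\mathcal{S}} = \frac{1}{\lvert \mathcal{S} \rvert} \sum_{t \in \mathcal{S}} H_t.
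\end{equation*}
These operators lie between $0$ and $I$. The last one is the expectation of $W_v$ for a symmetric random vector $v$ of the form $A^t b$, with $t \in \mathcal{S}$ and $b \in \mathcal{B}$. Take $M = 2N^4$ independent copies $v_1, ..., v_M$. The trace of $W_{v_1} \cdots W_{v_M}$ vanishes unless $\sum_i v_i \in k\Z^2$. In that case it has real part at least $k/2$ for large $N$, by (\ref{Equation 2.2}), (\ref{Equation 6.6}) and $M^2 e^{-N} \to 0$. By symmetry and the Cauchy-Schwarz inequality, this event has probability
\begin{equation*}
\sum_{b \in (\Z/k\Z)^2} \operatorname{Prob}(v_1 + \cdots + v_{M/2} \equiv b)^2 \geq k^{-2}.
\end{equation*}
Thus $k \lVert H_{\mathcal{S}} \rVert^M \geq \operatorname{tr} H_{\mathcal{S}}^M \geq 1/(2k)$. Since $\log k \leq N^3$, there is a unit vector $\phi$ with $\langle (I - H_{\mathcal{S}}) \phi, \phi \rangle \leq C/N$.\par
Finally, put $J = \lfloor \sqrt{N} \rfloor$ and $K = \tfrac{1}{T} \sum_{t=0}^{T - 1} H_t^J$. From $H_t^J \geq 0$ and $I - H_t^J \leq J(I - H_t)$, we get
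\begin{equation*}
\langle K\phi, \phi \rangle \geq \frac{\lvert \mathcal{S} \rvert}{T} \left( 1 - \frac{CJ}{N} \right) = \frac{1}{2} - \operatorname{o}(1).
\end{equation*}
As $W_b$ depends only on $b$ modulo $2k$, we have $H_{t + T} = H_t$, so $K$ commutes with $U$. Let $\psi_k$ be a unit eigenvector of $U$ in the top eigenspace of $K$. For each fixed $j \in \N$ and large $N$,
\begin{equation*}
\langle H^j \psi_k, \psi_k \rangle \geq \langle H^J \psi_k, \psi_k \rangle = \langle K \psi_k, \psi_k \rangle \geq \tfrac{1}{2} - \operatorname{o}(1).
\end{equation*}
By (\ref{Equation 2.2}), $\lVert H^j - Q_{f^j}^\hbar \rVert \to 0$, where $f = \tfrac{1}{2} + \tfrac{1}{4}(\cos 2\pi x + \cos 2\pi y)$. Pass to a subsequence with a semiclassical measure $\mu$. Then $\int_X f^j \, d\mu \geq \tfrac{1}{2}$ for all $j$. The functions $f^j$ decrease to the indicator function of the origin, so $\mu(\{0\}) \geq \tfrac{1}{2}$.
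\end{proof}

\appendix
\section{Pairs of Progressions in Dense Sets}
\label{Appendix A}
Szemer\'edi's Theorem \cite{S1975} states that, given $\sigma > 0$ and $r \in \N$, every set occupying a fraction at least $\sigma$ of a sufficiently long interval of integers contains a non-constant arithmetic progression with $r$ terms. We used the following consequence.

\begin{lemma}
\label{Lemma A.1}
For every $0 < \sigma < 1$ there is $J \in \N$, depending only on $\sigma$ and $d$, with the following property. Let $t_0 \in \N$, let $T$ be large in terms of $\sigma, d, t_0$, and let $E \subset \{1, ..., T\}$ with $\lvert E \rvert \geq \sigma T$. Then there are $\tau \in \Z$, $1 \leq s \leq J$ and a multiple $t$ of $s$ with $t_0 \leq t \leq J t_0$, such that $\tau + is$ and $\tau + t + is$ lie in $E$ for $0 \leq i \leq 2d$.
\end{lemma}
\begin{proof}
Let $J_0$ be a length for which Szemer\'edi's Theorem applies with density $\sigma/2$ and $r = 2d + 1$. Cut $\{1, ..., T\}$ into blocks of length $J_0$ and a shorter remainder. For large $T$, the set $E$ has density at least $\sigma/2$ in at least $\sigma T/(4J_0)$ blocks. Choose a progression in $E$ in each of them. At least $\sigma T/(4J_0^3)$ of these progressions have the same difference $s \leq J_0$ and the same initial term modulo $s$. Among their initial terms, we can select greedily at least $\sigma T/(4J_0^3 t_0)$ with mutual distances at least $t_0$. For large $T$, two of the selected terms differ by at most $8J_0^3 t_0/\sigma$. Take $J = \lceil 8J_0^3/\sigma \rceil$.
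\end{proof}

\section{Orders of Roots of Products of Cyclotomic Polynomials}
\label{Appendix B}
The following bound is of a well known type, and we include the short proof.

\begin{lemma}
\label{Lemma B.1}
Let $\Phi$ be a product of cyclotomic polynomials, and let $N_\Phi$ be the least common multiple of the orders of its roots. Then for all $Z \geq 3$,
\begin{equation*}
\log N_\Phi \leq 2Z + 2 (\deg \Phi) \frac{\log Z}{Z}.
\end{equation*}
\end{lemma}
\begin{proof}
Write $N_\Phi$ as a product of powers $q$ of distinct primes. By Chebyshev's estimate, those with $q \leq Z$ contribute at most $2Z$ to $\log N_\Phi$. Each $q > Z$ exactly divides the order $N$ of some root, and has $\varphi(q) \geq \max(2, q/2)$. For a given $N$, the sum of these numbers $\varphi(q)$ is at most their product, hence at most $\varphi(N)$. Summing over the distinct orders $N$ gives $\sum_{q > Z} q \leq 2 \deg \Phi$. The lemma follows since $\log q \leq q (\log Z)/Z$ for $q > Z$.
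\end{proof}

\end{document}
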